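\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\An}{\mathbb{A}}
\newcommand{\A}{\mathfrak{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\Sym}{\mathcal{S}}
\newcommand{\mat}{\mathsf{e}}
\newcommand{\Ca}{\mathsf{C}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\zd}{z^\dagger}
\newcommand{\bb}{\boldsymbol{\beta}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sech}{sech}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

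\begin{document}

\title{Completeness of Spinon States\\ in the Antiferromagnetic Heisenberg and XXZ Chains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The excitations of the infinite spin-$\frac12$ antiferromagnetic XXZ chain are determined for all anisotropies $\Delta\geq1$. The method comes from the operator-algebraic construction of quantum field theories with factorizing S-matrices: a half-chain is described by wedge-local fields whose creation and annihilation parts obey the Zamolodchikov-Faddeev relations.

For $\Delta>1$, the multi-spinon states created by these fields are shown to be orthonormal and complete, as conjectured by Davies, Foda, Jimbo, Miwa and Nakayashiki. It follows that the chain has exactly two pure ground states.

Estimates on the spinons created by a local observable, uniform in $\Delta$, then give access to the isotropic Heisenberg chain. For the ground states arising in the limit $\Delta\downarrow1$, the conjecture of Faddeev and Takhtajan is proved: the Hilbert space is the even part of a Fock space of two-component particles, and the Hamiltonian is the sum of their energies.
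\end{abstract}

\section{Introduction}

Although the Heisenberg antiferromagnet is the oldest model solved by the Bethe ansatz, its Hamiltonian has not been rigorously diagonalized in infinite volume. We consider it as a member of the XXZ family, with interaction
\begin{equation}\label{h}
h_k=-\tfrac12(\sigma^x_k\sigma^x_{k+1}+\sigma^y_k\sigma^y_{k+1})+\tfrac{\Delta}{2}\,\sigma^z_k\sigma^z_{k+1},\qquad k\in\Z,\quad \Delta=\cosh\la\geq1 .
\end{equation}
A rotation of every second spin reverses the sign of the first term, so $\Delta=1$ is the isotropic antiferromagnet. The dynamics $\alpha_t=e^{it\delta}$ of the quasi-local algebra $\A$ is given by $\delta(A)=\sum_k[h_k,A]$. A state $\omega$ is a ground state if $\omega(A^*\delta(A))\geq0$ for all local $A$ \cite{BR}. The problem is to describe the Hamiltonian in the GNS representation of such a state.

In 1981, Faddeev and Takhtajan \cite{FT} argued that for $\Delta=1$ every excitation consists of an even number of spin-$\frac12$ particles, now called {\em spinons}. According to their conjecture, the Hilbert space and the Hamiltonian are
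\begin{equation}\label{FT}
\bigoplus_{n\ {\rm even}}L^2\big(\{\beta_1<\dots<\beta_n\};(\C^2)^{\otimes n}\big),\qquad H=\sum_{j=1}^n\frac{\pi}{\cosh\beta_j}\,.
\end{equation}
For $\Delta>1$, Davies, Foda, Jimbo, Miwa and Nakayashiki \cite{DFJMN,JM} built a model of the state space from two representations of the quantum affine algebra $U_q(\widehat{sl}_2)$, and wrote down spinon states in terms of vertex operators. Their algebraic identities are theorems, while the orthogonality and completeness of these states were left as conjectures. The form factor expansions of dynamical correlation functions rest on them.

There is strong evidence for this picture. At $\Delta=1$, two spinons carry about $73\%$ of the spin structure factor \cite{Kar}, and four spinons nearly all of the rest \cite{CH}. An algebraic counterpart of the particle decomposition was found in \cite{FJK}, and the condensation of Bethe roots has been proved for the ground state and certain excited states \cite{Ko}. Completeness in the Hilbert space sense, however, seems to be known only over the ferromagnetic vacuum, where each sector is a few-body problem \cite{BT}. Even the list of ground states is open. For $\Delta>1$, two N\'eel ordered states exist \cite{ADW}. They are expected to be the only pure ground states (see \cite{Ry}), which Matsui proved for large $\Delta$ \cite{Ma}.

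In relativistic quantum field theory, completeness has been established for interacting models by Lechner \cite{L}, following a program of Schroer \cite{Sch}; see also \cite{BL,AL}. The idea is to study the algebra of a wedge rather than local fields. This algebra is generated by simple operators $\zd+z$, smeared with functions analytic in a strip, where $z,\zd$ satisfy the Zamolodchikov-Faddeev relations. A local observable commutes with the fields of a distant wedge. Its form factors are therefore analytic, and this yields compactness.

We carry this idea over to the spin chain. The wedge becomes a half-chain and the strip an annulus. The boost becomes Baxter's corner transfer matrix, in accordance with well-known analogies \cite{Th,Lu}. We prove that the smeared type II vertex operators of \cite{DFJMN} are bounded, and use translations to split them into $\zd$ and $z$. They are thus wedge-local fields in the above sense, and completeness reduces to the fact that they generate the wedge algebra.

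As our main results, we prove the completeness conjecture and classify the ground states for every $\Delta>1$, and we prove \eqref{FT} for every ground state of the isotropic chain which is obtained as a limit $\Delta\downarrow1$. In that limit the gap closes, and one has to exclude that a local observable creates infinitely many soft spinons.

Section 2 lists the facts taken from representation theory, and Section 3 constructs the spin observables. The wedge-local fields are studied in Section 4. Section 5 contains the results for $\Delta>1$ (Theorems \ref{thm:complete}, \ref{thm:H} and \ref{thm:gs}), and Section 6 the result for the isotropic chain (Theorem \ref{thm:FT}). Conclusions follow in Section 7, and one lemma is proved in the appendix.

\section{Vertex Operators}

Until the end of Section 5, $\la>0$ is fixed. We put
\[
x:=e^{-\la},\qquad q:=-x,\qquad \{z\}:=\prod_{n\geq0}(1-q^{4n}z),\qquad g:=\{q^2\}/\{q^4\}.
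\]
Let $V=\C^2$, with basis $v_\pm$ and matrix units $\mat_{ab}$, and let $v_{ab}:=v_a\otimes v_b$. A matrix $M$ on $V\otimes V$ has entries $M^{ab}_{cd}=\langle v_{ab},Mv_{cd}\rangle$, and $M_j$ is its action on the factors $j,j+1$ of $V^{\otimes n}$. The unit circle $\T$ carries its normalized Haar measure $d\xi$.

The six-vertex matrix $R$ and the spinon S-matrix $S:=-R$ are defined by
\begin{equation}\label{R}
\begin{aligned}
R(\zeta)v_{aa}&=r(\zeta)\,(\zeta^{-1}-x^2\zeta)\,v_{aa},\qquad
r(\zeta):=\frac{\{q^6\zeta^2\}\{q^4\zeta^{-2}\}}{\{q^4\zeta^2\}\{q^2\zeta^{-2}\}},\\
R(\zeta)v_{a,-a}&=r(\zeta)\big((1-x^2)\,v_{a,-a}+x(\zeta-\zeta^{-1})\,v_{-a,a}\big).
\end{aligned}
\end{equation}
This matrix solves the Yang-Baxter equation in braid form, is unitary on $\T$, and satisfies $R(\zeta)R(1/\zeta)=R(1)=1$. Since $r(1/x\zeta)=r(\zeta)$, one reads off
\begin{equation}\label{Rprop}
R^{c,-d}_{-a,b}(1/x\zeta)=R^{ac}_{bd}(\zeta),\qquad
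R(-\zeta)=-\sigma^z_2R(\zeta)\sigma^z_1,\qquad
R'(1)=-\frac{h_1}{\sinh\la}+{\rm const}.
\end{equation}
Momentum and energy of a spinon will be given by
\[
\tau(\xi):=\xi^{-1}\frac{\{q\xi^2\}\{q^3\xi^{-2}\}}{\{q\xi^{-2}\}\{q^3\xi^2\}},\qquad
\eps(\xi):=-\sinh\la\;\frac{\xi\tau'(\xi)}{\tau(\xi)}=\sinh\la\sum_{n\in\Z}\frac{(-1)^n\xi^{2n}}{\cosh n\la}.
\]
The function $\tau$ is odd, satisfies $\tau(1/\xi)=\tau(\xi/x)=1/\tau(\xi)$, and is holomorphic near the annulus $\An:=\{1\leq|\xi|\leq1/x\}$. Hence $|\tau|=1$ on $\partial\An$ and $|\tau|<1$ in the interior. By Poisson summation,
\begin{equation}\label{poisson}
\eps(ie^{i\la\beta/\pi})=\frac{\pi\sinh\la}{\la}\sum_{l\in\Z}\sech(\beta+\pi^2l/\la)>0,\qquad\beta\in\R .
\end{equation}

We now state the algebraic results that we use. They are taken from \cite[Chs.~5, 6 and Appendix]{JM}; see also \cite[Sec.~6]{DFJMN} and \cite[App.~A]{JKKKM}. Let $e_j,f_j,t_j$, $j=0,1$, be the Chevalley generators of $U_q(\widehat{sl}_2)$. Let $\VV=\VV_0\oplus\VV_1$ be the sum of the two irreducible integrable highest weight modules of level one, with highest weight vectors $u_i$, $t_ju_i=q^{\delta_{ij}}u_i$. We put $\eta:=(-1)^i$ on $\VV_i$, and define the degree $D$ and the charge $\Sigma$ by
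\[
Du_i=0,\quad [D,f_j]=f_j,\qquad \Sigma u_i=(i-\tfrac12)u_i,\quad[\Sigma,f_j]=2(-1)^jf_j .
\]
The characters are the same as in the undeformed case,
\begin{equation}\label{char}
\tr_{\VV_i}s^D=\prod_{n\geq1}(1-s^{2n-1})^{-1}.
\end{equation}
The vertex operators of type I and II are formal series $\Phi_a(\zeta)=\sum_n\Phi_{a,n}\zeta^n$ and $\Psi_a(\zeta)=\sum_n\Psi_{a,n}\zeta^n$, $a=\pm$. Their $n$-th coefficients raise the degree by $n$ and anticommute with $\eta$, and $[\Sigma,\Phi_a]=-a\Phi_a$, $[\Sigma,\Psi_a]=a\Psi_a$. They are uniquely determined by the intertwining relations
\begin{equation}\label{int}
\begin{aligned}
\Phi_-e_1&=e_1\Phi_-,&\Phi_+e_1&=e_1\Phi_++\zeta t_1\Phi_-,\\
\Phi_+f_1&=q^{-1}f_1\Phi_+,&\Phi_-f_1&=qf_1\Phi_-+\zeta^{-1}\Phi_+,\\
e_1\Psi_+&=q\Psi_+e_1,&e_1\Psi_-&=q^{-1}\Psi_-e_1+\zeta\Psi_+,\\
f_1\Psi_-&=\Psi_-f_1,&f_1\Psi_+&=\Psi_+f_1+\zeta^{-1}\Psi_-t_1^{-1},
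\end{aligned}
\end{equation}
the normalization $\Phi_{-,0}u_0=g^{1/2}u_1$, $\Psi_{+,0}u_0=g^{-1/2}u_1$, and the same conditions with the generator and module labels $0,1$ and the signs $\pm$ exchanged. In the notation of \cite{JM}, they are $g^{1/2}\Phi_a$ and $g^{-1/2}\Psi^*_a$. With $w=\zeta_2/\zeta_1$, they have the following properties.
\begin{itemize}
\item[V1)] Each matrix element of a product $X_a(\zeta_1)Y_b(\zeta_2)$ is a Laurent polynomial times the Taylor series of
\[
\frac{\{q^6w^2\}}{\{q^4w^2\}}\ \ (XY=\Phi\Phi),\qquad
\frac{\{w^2\}}{\{q^{-2}w^2\}}\ \ (\Psi\Psi),\qquad
\frac{\{q^3w^2\}}{\{qw^2\}}\ \ (\Phi\Psi,\ \Psi\Phi).
\]
(Between highest weight vectors these are the known two-point functions. All other matrix elements reduce to them by \eqref{int}.)
\item[V2)] The meromorphic continuations of the matrix elements satisfy
\begin{align*}
\Phi_b(\zeta_2)\Phi_a(\zeta_1)&=\textstyle\sum_{c,d}R^{ab}_{cd}(\zeta_1/\zeta_2)\,\Phi_d(\zeta_1)\Phi_c(\zeta_2),\\
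\Psi_a(\zeta_1)\Psi_b(\zeta_2)&=\textstyle\sum_{c,d}S^{cd}_{ab}(\zeta_1/\zeta_2)\,\Psi_c(\zeta_2)\Psi_d(\zeta_1),\\
\Phi_a(\zeta_1)\Psi_b(\zeta_2)&=\tau(\zeta_1/\zeta_2)\,\Psi_b(\zeta_2)\Phi_a(\zeta_1).
\end{align*}
\item[V3)] One has $\sum_a\Phi_{-a}(\zeta/x)\Phi_a(\zeta)=1$ and $\Phi_a(\zeta)\Phi_{-b}(\zeta/x)=\delta_{ab}$. The difference $\Psi_a(\zeta_1)\Psi_b(\zeta_2)-\frac12\delta_{a,-b}(1-w/x)^{-1}$ is regular at $w=x$.
\end{itemize}
On $\VV_i$, the charge fixes the parity of the degree, which gives
\begin{equation}\label{par}
\Psi_a(-\zeta)=a\,\Psi_a(\zeta)\,\eta .
\end{equation}
We write $\nu$ for the involution of $\VV$ exchanging the labels $0$ and $1$. Conjugation with $\nu$ maps $\Phi_a,\Psi_a,\Sigma$ to $\Phi_{-a},\Psi_{-a},-\Sigma$.

\begin{lemma}\label{lem:sp}
There is a scalar product on $\VV$ for which $u_0,u_1$ are unit vectors, $D,\Sigma,\eta,\nu$ are symmetric, and
\begin{equation}\label{adj}
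\Phi_{a,n}^*=x^n\Phi_{-a,-n},\qquad\Psi_{a,n}^*=x^n\Psi_{-a,-n}.
\end{equation}
\end{lemma}
\begin{proof}
The rules $t_j^*=t_j$, $f_j^*=q^{-1}e_jt_j^{-1}$ define an involution of the algebra. We take the corresponding contravariant form, which is non-degenerate because the $\VV_i$ are irreducible. With the Cartan matrix $a_{ij}=\pm2$,
\[
f_i^*f_j=q^{a_{ij}}f_jf_i^*+\delta_{ij}\,\frac{1-t_i^{-2}}{1-q^{-2}}.
\]
So the Gram matrix of the vectors $f_{j_1}\cdots f_{j_d}u_i$ is a Laurent polynomial in $q^2$. At $q^2=1$ it is the Gram matrix of the undeformed module, which is positive semidefinite \cite[Thm.~11.7]{Kac}. By \eqref{char}, its rank is constant for $0<q^2\leq1$, and hence so is its signature.

Taking adjoints in \eqref{int} shows that $\Phi_{-a}(1/x\bar\zeta)^*$ and $\Psi_{-a}(1/x\bar\zeta)^*$ satisfy the conditions defining $\Phi_a(\zeta)$ and $\Psi_a(\zeta)$. Uniqueness gives \eqref{adj}.
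\end{proof}
The completion of $\VV$ is denoted $\K=\K_0\oplus\K_1$.

\section{The Spin Chain and Its Wedge Algebra}

This section puts the Jimbo-Miwa description of the spins on a Hilbert space. The series for $\Phi\Phi$ converge for $|w|<x^{-2}$. By V3) and \eqref{adj}, the $\Phi_a(\zeta)$ with $\zeta\in\T$ are therefore bounded operators on $\K$, and
\[
\sum_a\Phi_a(\zeta)^*\Phi_a(\zeta)=1,\qquad\Phi_a(\zeta)\Phi_b(\zeta)^*=\delta_{ab}.
\]
From now on $\Phi_a$ means $\Phi_a(1)$. Then $\Phi_a(\zeta)=\zeta^D\Phi_a\zeta^{-D}$ and $x^D\Phi_a^*=\Phi_{-a}x^D$. The maps $\K\to V^{\otimes n}\otimes\K$ given by
\[
W(\zeta_1,\dots,\zeta_n)u:=\sum v_{a_1}\otimes\dots\otimes v_{a_n}\otimes\Phi_{a_n}(\zeta_n)\cdots\Phi_{a_1}(\zeta_1)u
\]
are unitary, and by V2),
\begin{equation}\label{WR}
W(\dots,\zeta_j,\zeta_{j+1},\dots)=R_j(\zeta_j/\zeta_{j+1})\,W(\dots,\zeta_{j+1},\zeta_j,\dots).
\end{equation}

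Let $\F$ be the space of Hilbert-Schmidt operators on $\K$. Operators on $\K$ always act on $\F$ by left multiplication, and $\B(\K)$ plays the role of the wedge algebra. Let $\Om_i\in\F$ be the unit vector obtained by normalizing $x^D|_{\K_i}$, and let $\Om:=\Om_0+\Om_1$. We define
\[
TX:=\sum_a\Phi_a^*X\Phi_{-a}^*,\qquad e^{isK}X:=e^{isD}Xe^{-isD},\qquad JX:=X^* .
\]
The operators $x^{2K}$ and $J$ are the modular data of $(\B(\K),\Om)$. The above relations show that $T$ is unitary, and that
\[
T\Om_i=\Om_{1-i},\qquad JTJ=T^*,\qquad TBT^*=\sum_a\Phi_a^*B\Phi_a\quad(B\in\B(\K)).
\]
The matrix units at site $k$ are represented by $\pi(\mat^{(k)}_{ab}):=T^{k-1}\Phi_a^*\Phi_bT^{1-k}$. For $A$ localized in $\{1,\dots,n\}$, this means $\pi(A)=W(1,\dots,1)^*A\,W(1,\dots,1)$. Hence $\pi$ is a representation of $\A$ in which $T$ implements the shift. One checks $J\pi(\mat^{(k)}_{ab})J=\pi(\mat^{(1-k)}_{-a,-b})$, first for $k=1$ and then by translation. So the {\em right half-chain} $k\geq1$ acts by left multiplications, and the {\em left half-chain} $k\leq0$ by right multiplications.

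\begin{lemma}{\bf(The boost)}\label{lem:boost}
For local $A$, the function $s\mapsto e^{isK}\pi(A)e^{-isK}$ is differentiable in norm. Its derivative at $0$ is $i\pi(\delta'(A))/\sinh\la$, where $\delta'(A):=\sum_kk\,[h_k,A]$.
\end{lemma}
\begin{proof}
Let $A$ be localized in $\{1,\dots,n\}$, and $\zeta=e^{is}$. Then $e^{isD}\pi(A)e^{-isD}=W^*AW$ with $W=W(\zeta,\dots,\zeta,1,\dots,1)$, where we take $n$ entries $\zeta$ and $n+1$ entries $1$. By \eqref{WR}, $W=MW(1,\dots,1,\zeta,\dots,\zeta)$. Here $M$ is a product of matrices $R_k(\zeta)$ in which each index $k\leq n$ occurs $k$ times. By \eqref{Rprop},
\[
M^*AM=A+is\,\delta'(A)/\sinh\la+O(s^2).
\]
The first two terms act only on the first $n+1$ factors, whose parameters are now all equal to $1$. This proves the claim for the right half-chain. For the left one, conjugate with $J$, which maps $K$ to $-K$ and $\pi(h_k)$ to $\pi(h_{-k})$. The general case follows by the product rule.
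\end{proof}

\section{Wedge-Local Spinon Fields}

The series for $\Psi\Psi$ diverge on the unit torus, so the type II operators need a different argument. Their exchange relation can be turned into an anticommutator with positive coefficients.

\begin{lemma}{\bf(Boundedness of the modes)}\label{lem:bound}
One has $\|\Psi_{a,n}\|^2\leq g^{-1}(1+x^{2n})$ for all $n\in\Z$.
\end{lemma}
\begin{proof}
Since $\Psi_{a,n}$ is homogeneous, it suffices to consider unit vectors $u$ of fixed degree. By \eqref{adj},
\[
b(w):=\sum_a\langle u,\Psi_{-a}(1)\Psi_a(w)u\rangle=\sum_nb_nw^n,\qquad b_n=x^{-n}\sum_a\|\Psi_{a,n}u\|^2 .
\]
The function
\[
\gamma(w):=(1+xw)\frac{\{q^6w^2\}}{\{q^4w^2\}}=(1+xw)\exp\sum_{n\geq1}\frac{q^{4n}w^{2n}}{n(1+q^{2n})}
\]
has non-negative Taylor coefficients, $\gamma(0)=1$ and $\gamma(x)=1/g$. So the coefficients of $d(w):=g\,\gamma(w)b(w)$ at $w=0$ satisfy $d_n\geq g\,b_n\geq0$.

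The eigenvalue of $R(\zeta)$ on $v_{+-}+v_{-+}$ is $\gamma(\zeta)/\gamma(1/\zeta)$. Hence V2) gives $d(1/w)=-d(w)$. By V1), $d$ is a Laurent polynomial divided by $(1-w^2/x^2)(1-xw)$. The antisymmetry excludes a pole at $-x$, and by V3) the singular part at $x$ is $(1-w/x)^{-1}$. Therefore
\[
d(w)=\frac1{1-w/x}+\frac1{1-xw}-1+\ell(w)
\]
with a Laurent polynomial $\ell(w)=-\ell(1/w)$. This yields $g\,b_n\leq d_n+d_{-n}=x^n+x^{-n}$.
\end{proof}

Let $\W$ be the algebra of functions on the two circles $\partial\An$ with absolutely summable Fourier coefficients, normed by the sum of their moduli. Let $\W_+$ be the subalgebra of boundary values of Laurent series $f=\sum_n\hat f_n\xi^{-n}$, for which $\|f\|=\sum_n|\hat f_n|(1+x^n)$. By Lemma \ref{lem:bound}, $\Psi_a(f):=\sum_n\hat f_n\Psi_{a,n}$ is a bounded map from $\W_+$ to $\B(\K)$.

The series for $\Phi\Psi$ and $\Psi\Phi$ converge for $|w|<x^{-1/2}$. So the last relation in V2) can be integrated over $\T$, which gives $\Phi_b\Psi_a(\tau f)=\Psi_a(f)\Phi_b$, that is,
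\begin{equation}\label{cov}
T\,\Psi_a(f)\,T^*=\Psi_a(\tau f),\qquad f\in\W_+ .
\end{equation}
We use this covariance to extend the field to test functions without analytic continuation. In this section, $c$ denotes constants which may depend on $\la$.

\begin{lemma}\label{lem:ext}
Let $f$ be smooth on $\partial\An$. There are $f_k\in\W_+$ with $\|f_k-\tau^kf\|\to0$ as $k\to\infty$. The norm limit
\[
\phi_a(f):=\lim_{k\to\infty}T^{-k}\Psi_a(f_k)T^k
\]
exists and does not depend on the choice of the $f_k$. Moreover,
\begin{equation}\label{extb}
\|\Psi_a(f_k)\|\leq c\,\big(\|f\|+\|\dot f\|+\|f_k-\tau^kf\|\big),
\end{equation}
where $\dot f$ is the angular derivative.
\end{lemma}
\begin{proof}
Let $\Ca:\W\to\W_+$ be the bounded projection which keeps the negative powers from the inner circle and the non-negative powers from the outer one. Put $\phi^k(f):=T^{-k}\Psi_a(\Ca\tau^kf)T^k$. By \eqref{cov},
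\[
\phi^{k+1}(f)-\phi^k(f)=T^{-k-1}\Psi_a\big(\Ca\tau(1-\Ca)\tau^kf\big)T^{k+1}.
\]
Let $f$ equal $(\xi/|\xi|)^n$ on one circle and vanish on the other. On the middle circle $|\xi|=x^{-1/2}$ we have $|\tau|\leq\vartheta<1$. Cauchy's estimate for the Laurent coefficients on that circle gives
\[
\|(1-\Ca)\tau^kf\|\leq c\,x^{-|n|/2}\vartheta^k .
\]
Also $\|\tau^k\|\leq c(1+k)$, since the $C^1$-norm dominates the norm of $\W$. We use the second bound as long as $x^{-|n|/2}\vartheta^k>1$, and the first one afterwards. It follows that $\phi^k(f)$ converges and $(1-\Ca)\tau^kf\to0$, both sequences being bounded by $c(1+|n|)$. Summing over Fourier modes gives all claims for $f_k=\Ca\tau^kf$. The general case follows from $f_k-\Ca\tau^kf=\Ca(f_k-\tau^kf)$.
\end{proof}

Thus $\phi_a$ is a distribution with values in $\B(\F)$. It agrees with $\Psi_a$ on smooth elements of $\W_+$ and satisfies \eqref{cov}. It also satisfies \eqref{par}, because $\tau$ is odd and $T\eta T^*=-\eta$. The involution $f^\sharp(\xi):=\overline{f(1/x\bar\xi)}$ fixes $\tau$, so \eqref{adj} gives $\phi_a(f)^*=\phi_{-a}(f^\sharp)$. For $\xi\in\T$ we define the distributions
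\[
\zd_a(\xi):=\phi_a(\xi),\qquad z_a(\xi):=\phi_{-a}(\xi/x)=\zd_a(\xi)^* .
\]
With $z^\#_a(f):=\int f(\xi)z^\#_a(\xi)\,d\xi$, the vertex operator then has the form of the wedge-local fields of \cite{Sch,L},
\begin{equation}\label{field}
\Psi_a(f)=\zd_a(f)+z_{-a}\big(f(\cdot/x)\big),\qquad f\text{ holomorphic near }\An .
\end{equation}
We write $\zd_{a,n}:=\zd_a(\xi^{-n})$, and $z_{a,n}$ for its adjoint. By \eqref{extb}, $\|z_{a,n}\|\leq c(1+|n|)$. Products of these distributions can therefore be smeared with smooth functions of several variables.

\begin{proposition}{\bf(Zamolodchikov-Faddeev relations)}\label{prop:ZF}
One has $z_a(\xi)\Om_i=0$ and, with $\delta_\T(w):=\sum_nw^n$,
\begin{align}
\zd_a(\xi)\zd_b(\xi')&=\sum_{c,d}S^{cd}_{ab}(\xi/\xi')\,\zd_c(\xi')\zd_d(\xi),\label{ZF1}\\
z_a(\xi)\zd_b(\xi')&=\sum_{c,d}S^{ac}_{bd}(\xi'/\xi)\,\zd_c(\xi')z_d(\xi)+\frac{\delta_{ab}}2\big(\delta_\T(\xi'/\xi)+b\eta\,\delta_\T(-\xi'/\xi)\big).\label{ZF2}
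\end{align}
\end{proposition}
\begin{proof}
Lemma \ref{lem:bound} and $\Psi_{a,n}x^D=x^{-n}x^D\Psi_{a,n}$ show that $\|\Psi_{a,n}\Om_i\|$ is bounded in $n\in\Z$. Hence $\|\Psi_a(f_k)\Om_i\|$ is controlled by the norm of $f_k$ on the inner circle alone. This norm tends to zero if $f$ is supported on the outer circle, which proves $z_a(\xi)\Om_i=0$.

Put $\zeta=1/w=\xi_1/\xi_2$ and $p(\zeta):=1-x^2\zeta^{-2}$. By \eqref{R}, $pS$ is holomorphic for $x^3<|\zeta|<x^{-2}$, so its Laurent coefficients $s_m$ are $O(x^{3|m|/2})$. By V1), V3) and \eqref{par}, the matrix elements of $p(\zeta)\Psi_a(\xi_1)\Psi_b(\xi_2)$ are holomorphic for $0<|w|<x^{-3}$, except for simple poles at $\pm x$ with known residues. We compare their Laurent expansions for $|w|<x$ and, using V2), for $x^{-1}<|w|<x^{-3}$. This gives the identity of formal series
\begin{multline}\label{formal}
p(\zeta)\Psi_a(\xi_1)\Psi_b(\xi_2)-\sum_{c,d}(pS)^{cd}_{ab}(\zeta)\Psi_c(\xi_2)\Psi_d(\xi_1)\\
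=\tfrac12(1-x^4)\,\delta_{a,-b}\big(\delta_\T(w/x)+b\eta\,\delta_\T(-w/x)\big).
\end{multline}
By continuity, it can be smeared with any two elements of $\W_+$.

Let $f,f'$ be smooth on $\partial\An$. We smear \eqref{formal} with $f_k(\xi_1)f'_k(\xi_2)$, conjugate with $T^{-k}$, and let $k\to\infty$. The second term on the left is $\sum_ms_m\Psi(\xi^{-m}f'_k)\Psi(\xi^mf_k)$. By \eqref{extb}, the operator products are $O((1+m^2)x^{-|m|})$ uniformly in $k$, so the limit can be taken term by term. The right hand side is a multiple of
\[
\int\big(f_k(\xi/x)+(-1)^kb\eta\,f_k(-\xi/x)\big)f_k'(\xi)\,d\xi .
\]
Since $\tau(\pm\xi/x)\tau(\xi)=\pm1$, this converges to $\int(f(\xi/x)+b\eta f(-\xi/x))f'(\xi)\,d\xi$.

So \eqref{formal} holds for $\phi$ as an identity of distributions on $\partial\An\times\partial\An$. If $\xi_2$ lies on the inner circle, $p$ has no zeros and we may divide by it. Taking $\xi_1$ on the inner circle gives \eqref{ZF1}. Taking it on the outer circle and using the first identity in \eqref{Rprop} gives \eqref{ZF2}.
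\end{proof}

\section{Completeness and Ground States for $\Delta>1$}

On $L^2(\T^n;V^{\otimes n})$, consider the {\em exchange maps} and {\em sign maps}
\[
F\mapsto S_j(\xi_{j+1}/\xi_j)F(\dots,\xi_{j+1},\xi_j,\dots),\qquad
F\mapsto(-1)^{i+n-j}\sigma^z_jF(\dots,-\xi_j,\dots).
\]
By the properties of $R$, they generate a unitary representation of the group of signed permutations. Let $\Hil_n^{(i)}$ be the space of invariant functions. For smooth $F$, put
\[
Z_n(F):=\sum_{a_1,\dots,a_n}\int F^{a_1\dots a_n}(\xi_1,\dots,\xi_n)\,\zd_{a_1}(\xi_1)\cdots\zd_{a_n}(\xi_n)\,d^n\xi .
\]
By \eqref{ZF1} and \eqref{par}, $Z_n(F)\Om_i$ depends only on the projection of $F$ onto $\Hil_n^{(i)}$.

\begin{theorem}{\bf(Completeness of the spinon states)}\label{thm:complete}
Let $\Delta>1$. The maps $F\mapsto n!^{-1/2}Z_n(F)\Om_i$ extend to a unitary from $\bigoplus_{i=0,1}\bigoplus_{n\geq0}\Hil^{(i)}_n$ onto $\F$.
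\end{theorem}
\begin{proof}
Let $F\in\Hil_n^{(i)}$ be smooth. In $z_a(\xi)Z_n(F)\Om_i$, move $z_a(\xi)$ to the right by \eqref{ZF2}. In the contraction with the $j$-th creation operator, $\eta$ takes the value $(-1)^{i+n-j}$, so the two delta functions contribute equally. The matrices collected on the way form the product $S_1(\xi_1/\xi)\cdots S_{j-1}(\xi_{j-1}/\xi)$, which moves the $j$-th argument of $F$ to the first place. So all $n$ terms agree, and
\begin{equation}\label{ann}
z_a(\xi)Z_n(F)\Om_i=n\,Z_{n-1}\big(F^{a\,\cdot}(\xi,\cdot)\big)\Om_i .
\end{equation}
By induction, the map is isometric for each $i$. The ranges for $i=0,1$ are orthogonal, as they consist of operators supported on $\K_i$.

The total range contains $\Om$, and by \eqref{field} it is invariant under the von Neumann algebra $\mathcal N\subset\B(\K)$ generated by $\eta$ and the $\Psi_{a,n}$. As $\B(\K)\Om$ is dense, it remains to show $\mathcal N=\B(\K)$.

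Let $\VV'$ be spanned by the monomials in the $\Psi_{a,n}$ applied to $u_0$. It contains $u_1$. By \eqref{int}, it also contains $f_1u_1=g^{1/2}\Psi_{-,1}u_0$ and $f_0u_0=g^{1/2}\Psi_{+,1}u_1$, while $f_1u_0=f_0u_1=0$. Again by \eqref{int}, $\VV'$ is invariant under $f_0$ and $f_1$. Hence $\VV'=\VV$, and $u_0$ is separating for $\mathcal N'$.

Now $\mathcal N'$ is invariant under conjugation with $e^{isD}$, and is therefore generated by homogeneous elements $Y$. If $Y$ has negative degree, then $Yu_0=0$ and so $Y=0$. Positive degrees are excluded by taking adjoints. In degree zero, $[Y,\eta]=0$ implies $Yu_0\in\C u_0$, so $Y$ is a scalar.
\end{proof}

We identify vectors with their wave functions. The $n$-spinon space is denoted $\F_n$, and the projection onto it $E_n$. By \eqref{ann}, $\|z_a(f)E_n\|\leq\sqrt n\,\|f\|_2$. By \eqref{cov}, $T$ multiplies wave functions by $\prod_j\tau(\xi_j)$ and exchanges the labels $i=0,1$.

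To find the action of the other symmetries, note that by \eqref{field},
\[
\Psi_{a_1,k_1}\cdots\Psi_{a_n,k_n}\Om_i=\zd_{a_1,k_1}\cdots\zd_{a_n,k_n}\Om_i+(\text{terms with fewer spinons}).
\]
So such monomials of length at most $n$ are total in $\F_0\oplus\dots\oplus\F_n$. The displayed monomial is an eigenvector of $K$ and of $X\mapsto[\Sigma,X]$, with eigenvalues $\sum k_j$ and $\sum a_j$. By \eqref{adj}, $J$ maps it to $\Psi_{-a_n,-k_n}\cdots\Psi_{-a_1,-k_1}\Om_{i+n}$, with labels modulo $2$. Hence these symmetries preserve each $\F_n$, and
\begin{equation}\label{KJ}
(e^{isK}F)(\xi)=F(e^{-is}\xi),\qquad
(JF)^{a_1\dots a_n}(\xi_1,\dots,\xi_n)=\overline{F^{-a_n\dots-a_1}(\xi_n,\dots,\xi_1)}.
\end{equation}
Likewise, $[\Sigma,\cdot\,]$ acts as the {\em charge} $\sum_j\sigma^z_j$, and $X\mapsto\nu X\nu$ as $\prod_j\sigma^x_j$.

Let $H$ be multiplication by $\sum_j\eps(\xi_j)$, and let $\omega_i:=\langle\Om_i,\pi(\cdot)\Om_i\rangle$.

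\begin{theorem}{\bf(Diagonalization of the Hamiltonian)}\label{thm:H}
Let $\Delta>1$.
\begin{enumerate}
\item[a)] $e^{itH}\pi(A)e^{-itH}=\pi(\alpha_t(A))$ for all $A\in\A$.
\item[b)] $\pi$ is the sum of four inequivalent irreducible representations, labelled by $i$ and the parity of $n$.
\end{enumerate}
Hence $\omega_0,\omega_1$ are pure ground states, with GNS spaces $\bigoplus_{n\ \rm even}\Hil^{(i)}_n$ and Hamiltonian $H$.
\end{theorem}
\begin{proof}
a) The smooth wave functions of finite particle number form a core for $H$. On this core, $H=\sinh\la\,(K-TKT^*)$ by \eqref{KJ} and the definition of $\eps$. By Lemma \ref{lem:boost}, the commutator form of $H$ with a local $\pi(A)$ is the image of $\sum_kk[h_k-h_{k+1},A]=\delta(A)$. So $\pi(A)$ preserves the domain of $H$, and $[H,\pi(A)]=\pi(\delta(A))$. Local elements are analytic for $\delta$ \cite[Thm.~6.2.4]{BR}, and the claim follows.

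b) We adapt the argument by which the wedge algebra is shown to be locally generated in \cite[Sec.~2]{L}. Let $B\in\B(\K)$ commute with the right half-chain. Since $W(1,\dots,1)$ is unitary, $B\in T^k\B(\K)T^{-k}$ for all $k\geq0$. So $JBJ$ commutes with all $T^{-k}\B(\K)T^k$, and hence with all $z_a(f)$. It follows that $JB\Om\in\F_0$, which means that $B$ is a combination of $1$ and $\eta$. Thus the right half-chain generates $\B(\K_0)\oplus\B(\K_1)$. The left half-chain generates the corresponding right multiplications, and b) follows.
\end{proof}

As $\eps$ is analytic and not constant, $H$ is absolutely continuous on $\F_0^\perp$. The gap above $\omega_i$ is $2\min\eps$, the value predicted in \cite{dCG}.

To find all ground states, we need a lemma which is proved in the appendix. A functional on $\A$ is called {\em normal} if it has the form $\tr(\rho\,\pi(\cdot))$ with $\rho$ of trace class.

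\begin{lemma}\label{lem:normal}
Let $\rho_l=E_{n'}\rho_lE_n$ be a sequence of operators bounded in trace norm. If the functionals $\tr(\rho_l\pi(\cdot))$ converge pointwise on $\A$, their limit is normal.
\end{lemma}

\begin{theorem}{\bf(Classification of the ground states)}\label{thm:gs}
For $\Delta>1$, every ground state is a convex combination of $\omega_0$ and $\omega_1$.
\end{theorem}
\begin{proof}
Let $\omega$ be a ground state and $\Lambda$ a finite interval. Let $H_\Lambda$ be the sum of the $h_k$ which meet $\Lambda$. The product state $\omega^\Lambda:=\omega|_\Lambda\otimes\omega_0|_{\Lambda^c}$ has the form $\sum_m\omega_0(B_m^*\,\cdot\,B_m)$, with $B_m$ localized in $\Lambda$ and $\sum_mB_m^*B_m=1$. It is thus given by a density matrix $\rho_\Lambda$ on $\F$, of energy
\[
\tr(\rho_\Lambda H)=\sum_m\omega_0(B_m^*\delta(B_m))=\omega^\Lambda(H_\Lambda)-\omega_0(H_\Lambda).
\]
The last expression with $\omega$ and $\omega_0$ interchanged is non-negative, because $\omega$ is a ground state. In the sum of the two expressions, all bonds inside $\Lambda$ cancel. Hence $\tr(\rho_\Lambda H)\leq8\|h_0\|$.

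As $\min\eps>0$, the mean spinon number of $\rho_\Lambda$ is bounded. So compressing $\rho_\Lambda$ to at most $n$ spinons changes it by $O(n^{-1/2})$ in trace norm, uniformly in $\Lambda$. Let $\Lambda\uparrow\Z$ along a suitable sequence. By Lemma \ref{lem:normal}, $\omega$ is within $O(n^{-1/2})$ of a normal functional for every $n$, and is therefore normal.

Choose its density matrix in $\pi(\A)''$. This algebra contains $e^{itH}$ by Theorem \ref{thm:H}, and $\omega$ is $\alpha_t$-invariant. So the density matrix commutes with $e^{itH}$. It is therefore supported on eigenvectors of $H$, that is, on $\F_0$.
\end{proof}

In particular, translation invariant ground states of periodic chains converge to $\frac12(\omega_0+\omega_1)$ as the length grows.

\section{The Isotropic Chain}

We now let $\la$ run through a sequence in $(0,1]$ which tends to zero, and along which $\omega_0$ converges to a state $\omega$. We pass to subsequences freely. Constants $c$ are independent of $\la$, but may depend on the local observables, particle numbers and Gaussians involved.

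Rapidities are introduced by $\xi=ie^{i\la\beta/\pi}$. Because of the sign maps, a wave function is determined by its values for $|\beta_j|<\pi^2/2\la$. Multiplying these values by $(\la/\pi^2)^{n/2}$ and extending by zero defines an isometry
\[
U_\la:\bigoplus_{n\ \rm even}\Hil_n^{(0)}\longrightarrow\widehat\G:=\bigoplus_{n\ \rm even}L^2(\R^n;V^{\otimes n}).
\]
For local $A$, we put $F^A_\la:=U_\la\pi(A)\Om_0$.

By \eqref{poisson} and $\tau(i)=-i$, we have locally uniformly
\[
\eps\to\pi\sech\beta,\qquad\tau\to e^{-ip(\beta)},\qquad p(\beta):=\tfrac\pi2+\arctan\sinh\beta\in(0,\pi).
\]
The eigenvalue of $R(\zeta)$ on $v_{aa}$ is $\zeta^{-1}\exp\big(-\sum_{n\geq1}\frac{\zeta^{2n}-\zeta^{-2n}}{n(1+e^{2n\la})}\big)$. Therefore, again locally uniformly,
\begin{equation}\label{S0}
S(e^{i\la\beta/\pi})\to S^0(\beta):=-\exp\Big(-2i\int_0^\infty\frac{\sin k\beta}{k(1+e^{\pi k})}\,dk\Big)\,\frac{\pi-i\beta\Pi}{\pi-i\beta},
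\end{equation}
where $\Pi v_{ab}:=ab\,v_{ba}$. Let $\G\subset\widehat\G$ consist of the functions invariant under the exchange maps formed with $S^0(\beta_{j+1}-\beta_j)$, and let $\Sym$ be the projection onto $\G$. Restriction to ordered rapidities, with a factor $\sqrt{n!}$, identifies $\G$ with the space in \eqref{FT}.

The first task is to control the soft spinons. We measure them with the boosted Hamiltonian, whose relation to the density of holes is familiar from the Bethe ansatz \cite{IQDB}.

\begin{proposition}{\bf(Infrared bound)}\label{prop:IR}
Let $A$ be local and $b\geq0$. Then
\[
\sum_n\int\#\{j:|\beta_j|\geq b\}\;\|F^A_{\la,n}(\bb)\|^2\,d^n\bb\leq\frac c{1+b}.
\]
\end{proposition}
\begin{proof}
Since $T^2$ multiplies by a phase, we may take $A$ localized in $\{1,\dots,L\}$. Let $\zeta=e^{is}$ and $M:=R_1(\zeta)\cdots R_L(\zeta)$, and write
\[
M(A\otimes1)M^*=\sum_{a,a'}\mat_{aa'}\otimes A_{aa'}(s).
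\]
We regard the $A_{aa'}(s)$ as localized in $\{1,\dots,L\}$. By \eqref{WR}, $W(\zeta,1,\dots,1)=MW(1,\dots,1,\zeta)$, and so $\pi(A)=\sum\Phi_a(\zeta)^*\pi(A_{aa'}(s))\Phi_{a'}(\zeta)$. In terms of $T_s:=e^{isK}Te^{-isK}$, this reads
\begin{equation}\label{Ts}
T_s^*\pi(A)T_s=\sum_{a,a'}e^{isK}\pi(\mat^{(0)}_{aa'})e^{-isK}\;\pi(A_{aa'}(s)).
\end{equation}

Put $\kappa:=\la+|\sin s|$. Then $|\zeta^{-1}-x^2\zeta|\geq\kappa/c$. By \eqref{R}, $R(\zeta)$ is a phase times a matrix $\Pi+O(\la/\kappa)$ whose $s$-derivative is $O(1/\kappa)$. The product $\Pi_1\cdots\Pi_L$ is a cyclic shift times a product of matrices $\sigma^z$, so it conjugates $A\otimes1$ into some $1\otimes\tilde A$. Hence
\[
\|A_{aa'}(s)-\delta_{aa'}\tilde A\|\leq c\la/\kappa,\qquad\|\partial_sA_{aa'}(s)\|\leq c/\kappa .
\]
By Lemma \ref{lem:boost}, the boosted matrix units in \eqref{Ts} have derivatives of norm at most $c/\la$. The term $\delta_{aa'}\tilde A$ does not contribute to the derivative of \eqref{Ts}, since $\sum_a\mat_{aa}=1$. So this derivative has norm at most $c/\kappa$.

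Applying \eqref{Ts} to $\Om_1$ gives $\|\partial_sT_s^*\pi(A)\Om_0\|\leq c/\kappa$. Now $T_s$ multiplies by $\prod_j\tau(e^{-is}\xi_j)$, and the $s$-derivative of this product has modulus $\sum_j\eps(e^{-is}\xi_j)/\sinh\la$. The square of a sum of positive terms dominates the sum of their squares. With $s=\la t/\pi$ and \eqref{poisson}, we obtain
\[
\sum_n\int\sum_{j=1}^n\sech^2(\beta_j-t)\,\|F^A_{\la,n}(\bb)\|^2\,d^n\bb\leq\frac{c\la^2}{\kappa^2}\leq\frac{c}{1+t^2},\qquad|t|\leq\frac{\pi^2}{2\la}.
\]
Integration over $b-1\leq|t|\leq\pi^2/2\la$ proves the claim.
\end{proof}

Regularity in the rapidities comes from wedge-locality, as in \cite[Lemma 4.1]{L}. Let $\varphi(\beta)=e^{-(\beta-\beta_0)^2}$ and $\varphi_k(\beta):=e^{-ik\beta}\varphi(\beta)$, $k\geq0$. We put
\[
y_k:=\zd_a(f),\qquad f(ie^{i\la\beta/\pi}):=\la^{-1/2}\sum_{l\in\Z}\varphi_k(\beta+2\pi^2l/\la).
\]
The function $f$ is holomorphic on $\C\setminus\{0\}$, and the outer circle corresponds to ${\rm Im}\,\beta=-\pi$. Hence $\|f\|_2\leq c$ and $\|f(\cdot/x)\|_2\leq ce^{-\pi k}$. The field \eqref{field} commutes with the left half-chain. For $A$ localized there, we conclude
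\begin{equation}\label{comm}
\|y_kE_n\|\leq c,\qquad\|E_{n'}[y_k,\pi(A)]E_n\|\leq c\,e^{-\pi k}.
\end{equation}

\begin{proposition}{\bf(Convergence of the form factors)}\label{prop:conv}
Along a subsequence, $F^A_\la$ converges in norm to some $F^A\in\G$ for every local $A$. For each $v\in V\otimes V$, the function $\langle v,F^A_2(\bb)\rangle$ is either zero almost everywhere or non-zero almost everywhere.
\end{proposition}
\begin{proof}
Fix an even $n\geq2$. Let $\hat G$ denote the Fourier transform of $G$, with kernel $e^{i\sum k_j\beta_j}$. We say that a bounded sequence $G_\la$ in $L^2(\R^n;V^{\otimes n})$ has property $(j,\pm)$ if
\[
\lim_{b\to\infty}\limsup_\la\int_{\pm k_j>b}\|\hat G_\la\|^2=0 .
\]
This property survives multiplication by matrix functions which converge uniformly to an element of $C_c(\R^n)$. Indeed, such a limit is uniformly approximated by functions with compactly supported Fourier transform.

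Let $A$ lie in the left half-chain. As $y_k^*\Om_0=0$, \eqref{comm} gives $\|y_k^*E_n\pi(A)\Om_0\|\leq ce^{-\pi k}$. By \eqref{ann}, this is a bound on the Fourier transform in $\beta_1$ of $\varphi(\beta_1)F^A_{\la,n}$, with the wave function continued periodically in $\beta_1$ rather than by zero. The difference between the two continuations vanishes in the limit, because of the Gaussian factor. So $\varphi(\beta_1)F^A_{\la,n}$ has property $(1,+)$. If $A$ lies in the right half-chain, we apply $J$ and find by \eqref{KJ} that $\varphi(\beta_n)F^A_{\la,n}$ has property $(n,-)$.

Any local $A$ can be moved into either half-chain by a power of $T^2$, which multiplies by a locally uniformly convergent phase. Hence $\chi F^A_{\la,n}$ has both properties for every $\chi\in C_c(\R^n)$. The exchange maps bring any variable to the first or last place, and by \eqref{S0} their coefficients converge. So $\chi F^A_{\la,n}$ has all properties $(j,\pm)$, and is precompact by the Kolmogorov-Riesz theorem. Proposition \ref{prop:IR} removes the cutoff and the restriction to fixed $n$. A diagonal argument gives the first claim.

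For $A$ in the left half-chain, the exponential bound passes to the limit. So for almost every $\beta_2$, the function $\beta_1\mapsto\varphi(\beta_1)\langle v,F_2^A(\beta_1,\beta_2)\rangle$ is the boundary value of a Hardy function on a strip. Its zero set is then null or conull. The same holds in $\beta_2$ for the right half-chain, and even translations do not change zero sets. The second claim follows by Fubini's theorem.
\end{proof}

From now on $\delta$ and $\delta'$ refer to $\Delta=1$, and $H$ is multiplication by $\pi\sum_j\sech\beta_j$. We take limits in Theorem \ref{thm:H} and Lemma \ref{lem:boost}. With $\partial:=\sum_j\partial/\partial\beta_j$ acting on distributions, this gives
\begin{equation}\label{lim}
\langle F^A,F^B\rangle=\omega(A^*B),\qquad HF^A=F^{\delta(A)},\qquad i\pi\,\partial F^A=F^{\delta'(A)}.
\end{equation}
So $\omega$ is a ground state, and its GNS space is the closure $\G_\omega\subset\G$ of the set of all $F^A$. It remains to show that $\G_\omega$ contains every wave function.

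Let $\I(\bb)\subset V^{\otimes n}$ be spanned by the $F^A_n(\bb)$, where $A$ runs through the products of matrix units, and let $P(\bb)$ be the projection onto $\I(\bb)$. By translation, it suffices to take $A$ from one half-chain. The spanning vectors have definite charge, and $P$ commutes with the exchange maps. All statements about $\I(\bb)$ are meant almost everywhere.

\begin{lemma}\label{lem:P}
\begin{enumerate}
\item[a)] The projection onto $\G_\omega$ is $P\Sym$.
\item[b)] Let $m,n\geq2$ be even, $\bb\in\R^m$ and $\bb'\in\R^n$. Then
\[
P(\bb,\bb')(v\otimes v')=P(\bb)v\otimes v',\qquad v\in V^{\otimes m},\ v'\in\I(\bb').
\]
\end{enumerate}
\end{lemma}
\begin{proof}
a) Let $Q_l$ be multiplication by $\sum_j\sech^{(l)}(\beta_j)$. As $Q_{l+1}=[\partial,Q_l]$, \eqref{lim} shows that each $Q_l$ preserves the set of all $F^A$. These vectors are analytic for $H$, and hence for $Q_l$, because $|Q_l|\leq c_lH$. So $e^{isQ_l}$ preserves $\G_\omega$.

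The values of the $Q_l$ determine the function $t\mapsto\sum_j\sech(\beta_j-t)$, whose poles determine $n$ and the $\beta_j$ up to order. Thus $\G_\omega$ is invariant under multiplication by all bounded symmetric Borel functions. If $G\in\G$ is orthogonal to $\G_\omega$, the symmetric functions $\langle G(\bb),F^A(\bb)\rangle$ must therefore vanish. This means $PG=0$, and proves a).

b) Let $\pi_0(A)$ be the weak limit of $U_\la\pi(A)U_\la^*$ along a subsequence. Then $\pi_0(A)F^B=F^{AB}$ and $\pi_0(A)^*=\pi_0(A^*)$. So $\pi_0(A)$ commutes with $P\Sym$.

Let a subscript $k$ denote multiplication by $e^{-ik(\beta_1+\dots+\beta_m)}$. We claim that for $A$ in the left half-chain and $G\in L^2(\R^m;V^{\otimes m})$,
\begin{equation}\label{cluster}
\big(\pi_0(A)\Sym G_k\big)_{m+n}-\tbinom{m+n}{n}^{1/2}\,\Sym(G_k\otimes F_n^A)\longrightarrow0\qquad(k\to\infty).
\end{equation}
By density, we may take $G$ to be a product of Gaussians and basis vectors. Let $Y$ be the corresponding product of $m$ operators $y_k$. It acts by taking tensor products and averaging over the exchange and sign maps. So as $\la\to0$, the vectors $U_\la Y\Om_0$ and $U_\la YE_n\pi(A)\Om_0$ converge to $\Sym G_k$ and to the second term of \eqref{cluster}, up to a common positive constant. By \eqref{comm}, $\|E_{m+n}[Y,\pi(A)]\Om_0\|\leq ce^{-\pi k}$, and \eqref{cluster} follows.

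Now let $G=\Sym G$. We apply $P\Sym$ to \eqref{cluster} and compare with \eqref{cluster} for $PG$. This gives $\Sym X_k\to0$, where $X:=P(G\otimes F^A_n)-PG\otimes F^A_n$. Expand $\|\Sym X_k\|^2=\langle X_k,\Sym X_k\rangle$ as a mean over permutations. Each permutation preserving $\{1,\dots,m\}$ contributes $\|X\|^2$. The other terms tend to zero by the Riemann-Lebesgue lemma. Hence $X=0$.
\end{proof}

By b), the spaces $\I$ are closed under tensor products. They are also closed under {\em contraction}: if $X\in\I(\bb,\bb')$ and $v'\in\I(\bb')$, then pairing the last $n$ factors of $X$ with $v'$ gives a vector in $\I(\bb)$. To use these operations, we need one two-spinon vector to start from.

\begin{lemma}\label{lem:v0}
The vector $v_0:=v_{+-}-v_{-+}$ lies in $\I(\beta_1,\beta_2)$.
\end{lemma}
\begin{proof}
The vectors $\Sigma\Om_i\in\F$ have charge zero and are annihilated by $K$. Conjugation with $\nu$ maps $\Sigma\Om_0$ to $-\Sigma\Om_1$. So the sum of their two-spinon wave functions has the form $G(\xi_2/\xi_1)\,v_0$. From $[\Sigma,\Phi_a]=-a\Phi_a$ we get $(1-T)\Sigma\Om=\pi(\sigma_1^z)\Om$. Thus
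\begin{equation}\label{G}
\big(1-\tau(\xi_1)\tau(\xi_2)\big)\,G(\xi_2/\xi_1)\,v_0
\end{equation}
is the sum of the two-spinon wave functions of $\pi(\sigma_1^z)\Om_0$ and $\pi(\sigma^z_1)\Om_1=T\pi(\sigma^z_0)\Om_0$. After rescaling, \eqref{G} therefore converges to a function with values in $\I(\bb)$. By the symmetry $\nu$, this limit is $\langle v_0,F_2^{\sigma^z_1}\rangle\,v_0$. In view of Proposition \ref{prop:conv}, we only have to show that it is not identically zero. Since $e^{-i(p(\beta_1)+p(\beta_2))}\neq1$, it is enough to show that
\[
G_\la(\beta):=\la\,G(e^{i\la\beta/\pi}),\qquad|\beta|\leq\pi^2/\la,
\]
does not tend to zero in $L^2_{\rm loc}$.

For $w\in\T$, the function $\xi\mapsto\tau(\xi)\tau(w\xi)$ has winding number $-2$, so it takes the value $-1$. Its Lipschitz constant is at most $c/\la$. Hence $\int|1-\tau(\xi)\tau(w\xi)|^2d\xi\geq\la/c$. As \eqref{G} has norm at most $2$, we obtain $\|G_\la\|_2\leq c$.

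For a lower bound, put
\[
c_n:=\langle\Sigma\Om,\zd_{+,n}\zd_{-,-n}\Om\rangle=\sqrt2\int\overline{G(w)}\,w^n\,dw,\qquad
\mu:=\tfrac12\langle\Sigma\Om,\eta\Om\rangle=\tfrac12\omega_0(\sigma^z_1).
\]
By \eqref{ZF2}, $z_{a,n}\zd_{a,n}\Om=\frac12(1+a(-1)^n\eta)\Om$. Together with \eqref{field} and the symmetry $\nu$, this gives
\begin{align*}
\langle\Sigma\Om,\Psi_{+,n}\Psi_{-,-n}\Om\rangle&=c_n-(-x)^n\mu,\\
\langle(\Sigma+1)\Om,\Psi_{-,-n}\Psi_{+,n}\Om\rangle&=-c_{-n}+(-x)^{-n}\mu+x^{-n}.
\end{align*}
By cyclicity of the trace, the first line is $x^{2n}$ times the second. So
\[
x^{-n}c_n+x^nc_{-n}=1+2(-1)^n\mu .
\]
Multiply by $\la e^{-\la^2n^2}$ and sum over $n$. The right hand side tends to $\sqrt\pi$. By Poisson summation, the left hand side is bounded by $c\int|G_\la(\beta)|e^{-\beta^2/4\pi^2}d\beta$. Since $\|G_\la\|_2\leq c$, this excludes $G_\la\to0$ in $L^2_{\rm loc}$.
\end{proof}

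\begin{theorem}{\bf(Proof of the Faddeev-Takhtajan conjecture)}\label{thm:FT}
Let $\omega$ be any weak$^*$ limit point of $\omega_0$ as $\Delta\downarrow1$. Then $\omega$ is a pure ground state of the isotropic chain. There is a unitary from its GNS space onto $\G$ under which the Hamiltonian becomes multiplication by
\[
\sum_{j=1}^n\frac{\pi}{\cosh\beta_j}=\sum_{j=1}^n\pi\sin p(\beta_j),
\]
and the translation by two sites becomes multiplication by $\prod_je^{-2ip(\beta_j)}$. In particular, the spectrum is absolutely continuous apart from the simple eigenvalue $0$. Moreover, $\sum_nn\|F_n^A\|^2<\infty$ for every local $A$.
\end{theorem}
\begin{proof}
We first show $v_{++}\in\I(\beta_1,\beta_2)$. The symmetries $T$ and $\nu$ give $\omega(\sigma^z_1+\sigma^z_2)=0$. So one of the vectors $F^{\sigma^+_1},F^{\sigma^+_2}$ is non-zero, and it has charge $2$. Let $n$ be minimal such that $\I(\bb)$ contains a non-zero vector $X$ of charge $2$, for $\bb$ in a subset of $\R^n$ of positive measure.

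Suppose $n\geq4$. Permute the rapidities, transform $X$ by the corresponding product of matrices $S^0_j$, and contract the last two factors with $v_0$. By Lemmas \ref{lem:P} and \ref{lem:v0} and the minimality of $n$, the result is zero. For distinct rapidities, each $S^0_j$ is a combination of $1$ and $\Pi_j$ in which $\Pi_j$ has a non-zero coefficient. By induction on the length of the permutation, the contraction therefore also vanishes after any product of the $\Pi_j$ has been applied to $X$.

Apply $\sigma^z$ to every second factor. This turns $\Pi_j$ into the ordinary flip and $v_0$ into $\pm(v_{+-}+v_{-+})$. So the components of the transformed $X$ change sign whenever an index $+$ is exchanged with an index $-$. Each component of charge $2$ contains indices $+,+,-$ at three places. Keeping the other indices fixed, we find
\[
X^{++-}=-X^{+-+}=X^{-++}=-X^{++-}.
\]
Thus $X=0$, a contradiction. Hence $n=2$, and by Proposition \ref{prop:conv}, $v_{++}\in\I(\beta_1,\beta_2)$ almost everywhere. The same argument applies to $v_{--}$.

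Now take $v_{++}\otimes v_{--}$, exchange the two middle rapidities, and contract the last two factors with $v_0$. By \eqref{S0}, the result is a non-zero multiple of $v_{+-}$. So $\I(\beta_1,\beta_2)=V\otimes V$. Taking tensor products gives $P=1$, and Lemma \ref{lem:P} a) yields $\G_\omega=\G$.

The Hamiltonian is identified by \eqref{lim}, since the $F^A$ are analytic vectors for it. The translation is identified by taking the limit of $T^2$. A ground state whose Hamiltonian has a one-dimensional kernel is pure \cite[Sec.~5.3.3]{BR}. The last claim is Proposition \ref{prop:IR} with $b=0$.
\end{proof}

\section{Conclusions}

The spinon description of the antiferromagnetic chain has been shown to be exact for $\Delta>1$ and in the isotropic limit. In particular, the expansion
\[
\omega(A^*\alpha_t(B))=\sum_{n\ \rm even}\int e^{i\pi t\sum_j\sech\beta_j}\,\langle F_n^A(\bb),F_n^B(\bb)\rangle\,d^n\bb
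\]
and its analogue for $\Delta>1$ converge absolutely, uniformly in $t$, for all local $A$ and $B$. As in \cite{L}, no explicit formula for a form factor was needed.

The logic differs from the relativistic construction in one respect. There the Fock space is given, and modular nuclearity produces a type I factor and local observables. Here the local observables and a type I wedge algebra are given, and the wedge-local fields produce the Fock space. The compactness which follows from wedge-locality is needed only when the gap closes.

Several questions remain. For $\Delta=1$ we have treated the ground states obtained as limits $\Delta\downarrow1$, which is how the isotropic chain is reached in \cite{JM}. We have not shown that there are no others, nor compared them with limits of finite isotropic chains. We have also not identified the spinon states as incoming and outgoing states of a scattering theory, so $S$ appears here only as an exchange matrix. Finally, the gapless regime $|\Delta|<1$ is not a limit of the massive one, and will require a different starting point.

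\appendix
\section{Proof of Lemma \ref{lem:normal}}

For $L\geq0$, let $\mathcal Y_L$ be the family of the operators $z_{a,k}$ and $Jz_{a,k}J$ with $a=\pm$, $k\geq L$. They remove a spinon far to the right and far to the left, respectively. We need two facts about them.

First, for local $A$,
\begin{equation}\label{far}
\lim_{L\to\infty}\sum_{y\in\mathcal Y_L}\|[y,\pi(A)]\|=0 .
\end{equation}
If $A$ lies in the left half-chain, \eqref{field} gives $\|[z_{a,k},\pi(A)]\|\leq c(1+|k|)\min\{1,x^k\}$. Conjugation with a power of $T$ convolves the modes $z_{a,k}$ with an exponentially decaying sequence. So the exponential decay for $k\to+\infty$ holds for every local $A$. Since $J$ preserves the local observables, \eqref{far} follows.

Second, for $n\geq1$ the operator $N_L:=\sum_{y\in\mathcal Y_L}y^*y$ on $\F_n$ has essential spectrum in $[1,2n]$. Let $\Theta^j_I$ project onto the span of the powers $\xi_j^{-k}$, $k\in I$. By \eqref{ann} and \eqref{KJ},
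\[
\langle F,N_LF\rangle=n\|\Theta^1_{\geq L}F\|^2+n\|\Theta^n_{\leq-L}F\|^2\leq2n\|F\|^2.
\]
The exchange maps move the $j$-th variable to the first place, at the cost of a continuous unitary matrix function. Approximating this function by trigonometric polynomials, we get
\[
\|\Theta^j_{\geq L'}F\|\leq\|\Theta^1_{\geq L}F\|+o(1)\|F\|\qquad(L'\to\infty).
\]
In the same way, $\Theta^j_{\leq-L'}$ is controlled by $\Theta^n_{\leq-L}$. The projection $\prod_j\Theta^j_{(-L',L')}$ has finite rank. Hence $\liminf\langle F_l,N_LF_l\rangle\geq1$ for every weakly null sequence of unit vectors $F_l$, as claimed. We may therefore write $E_n=C_L+Y_LN_L$, with operators on $\F_n$ such that $C_L$ has finite rank and $\|Y_L\|\leq2$.

The lemma now follows by induction on $n$, for all $n'$ at once. Passing to a subsequence and subtracting its weak$^*$ limit, we may assume $\tr(\rho_lC)\to0$ for all compact $C$. For $n=0$ this finishes the proof, since $E_0$ has finite rank. For $n\geq1$, put
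\[
\rho'_{l,L}:=\sum_{y\in\mathcal Y_L}y\rho_lY_Ly^* .
\]
This operator maps $\F_{n-1}$ to $\F_{n'-1}$, and vanishes if $n'=0$. By the Cauchy-Schwarz inequality, $\|\rho'_{l,L}\|_1\leq4\sqrt{nn'}\,\|\rho_l\|_1$. We have
\[
\tr(\rho_l\pi(A))=\tr(\rho_lC_L\pi(A))+\tr(\rho'_{l,L}\pi(A))+\sum_{y\in\mathcal Y_L}\tr\big(\rho_lY_Ly^*[y,\pi(A)]\big).
\]
Choose $L=L_l\to\infty$ so slowly that the first term tends to zero for all local $A$. The last term tends to zero by \eqref{far}, because $\|Y_Ly^*\|\leq2\sqrt n$. So the sequences $\rho_l$ and $\rho'_{l,L_l}$ define the same limit functional, which is normal by the induction hypothesis.\hfill$\square$

\end{document}
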